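\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}

\title{Full rainbow matchings and their application to correspondence
edge-coloring of multigraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that if the edges of a multigraph of chromatic index $k$ are partitioned
into matchings of size at least $k+o(k)$, then some matching meets all the parts.
For bipartite multigraphs, this settles the asymptotic form of a conjecture of
Delcourt and Postle, whose exact form is false. As a consequence, Kahn's theorem
on list edge-coloring of multigraphs extends to correspondence assignments that
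are consistent around each vertex.
\end{abstract}

\section{Introduction}

Rainbow matchings go back to Euler's work on transversals of Latin squares.
Suppose that the edges of a multigraph $G$ are partitioned into \emph{classes}.
A \emph{full rainbow matching} is a matching of $G$ with exactly one edge in each
class. (Our multigraphs are finite and have no loops.) A Latin square of order $n$
is a partition of $K_{n,n}$ into $n$ matchings of size $n$, and its transversals
are the full rainbow matchings. These need not exist, but Aharoni and
Berger~\cite{AB} conjectured that any $n$ matchings of size $n+1$ in a bipartite
multigraph have a full rainbow matching. Pokrovskiy~\cite{Pok} proved that size
$n+o(n)$ is enough, and Munh\'a Correia, Pokrovskiy and Sudakov~\cite{CPS} proved
this for all multigraphs.

List edge-coloring leads to a question of the same kind, in which the number of
classes is unbounded. Recall that the \emph{chromatic index} $\chi'(G)$ is the
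least number of matchings needed to cover the edges of $G$. Galvin~\cite{Gal}
showed that the edges of a bipartite multigraph $G$ can be properly colored from
any lists of size $\chi'(G)$. Kahn showed that lists of size $(1+o(1))\chi'(G)$
suffice for simple graphs~\cite{KahnList}, and later for all
multigraphs~\cite{KahnMulti}.

The usual tool for such problems is the nibble method, which builds the matching
in many small random steps. It relies on the two ends of an edge being covered
almost independently, and this fails when they are joined by many parallel edges.
The results above get around this in different ways. The switching arguments
of~\cite{CPS,Pok} use that there are only $n$ classes, while Kahn~\cite{KahnMulti}
uses that the edges of a class (the possible colors of one edge) lie in different
components of the underlying rainbow matching problem. We need neither property.
We first decide which pairs of vertices of large multiplicity will be used,
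without deciding which classes will use them, and what remains is a problem for
the nibble. This gives the following result.

\begin{theorem}\label{thm-main}
There exists $\delta>0$ such that the following holds for all sufficiently large
integers $k$. If $G$ is a multigraph with $\chi'(G)\le k$ whose edges are
partitioned into matchings of size at least $k+k^{1-\delta}$, then $G$ has a full
rainbow matching.
\end{theorem}

The leading term is best possible. Take $k-1$ disjoint pairs of vertices and join
each pair by $k$ parallel edges, one from each of $k$ classes. The classes have
size $k-1$, and there is no matching of size $k$.

\subsection{Correspondence edge-coloring}

Correspondence coloring, due to Dvo\v{r}\'ak and Postle~\cite{DvP}, lets the pairs
of conflicting colors vary from one adjacency to another. We use the following
version of their definitions for edges. Let $[q]=\{1,\ldots,q\}$, and let $E(v)$
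be the set of edges incident with a vertex $v$.

\begin{definition}
Let $G$ be a multigraph.
\begin{itemize}
\item An \emph{edge $q$-correspondence assignment} $C$ gives, for each vertex $v$,
a graph $C_v$ on $E(v)\times[q]$. Its edges consist of a partial matching between
$\{e\}\times[q]$ and $\{e'\}\times[q]$ for each two distinct $e,e'\in E(v)$.
\item A \emph{$C$-coloring} is a map $\varphi:E(G)\to[q]$ such that
$\{(e,\varphi(e)):e\in E(v)\}$ is independent in $C_v$ for every $v$.
\item The assignment is \emph{locally consistent} if for every $v$ and every
$e\in E(v)$, no component of $C_v$ has two vertices in $\{e\}\times[q]$.
\end{itemize}
\end{definition}

Every list assignment yields a locally consistent correspondence assignment, by
matching equal colors. The converse fails, since following the correspondences
around a cycle of $G$ may permute the colors arbitrarily. In the next lemma we
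treat components as colors, as is done for consistent assignments in~\cite{DvP},
but at each vertex separately.

\begin{lemma}\label{lemma-translate}
Let $C$ be a locally consistent edge $q$-correspondence assignment for a multigraph
$G$. There is a multigraph $G^*$ with $\chi'(G^*)\le\chi'(G)$, with edges
partitioned into matchings of size $q$, such that every full rainbow matching of
$G^*$ gives a $C$-coloring of $G$.
\end{lemma}
\begin{proof}
The vertices of $G^*$ are the pairs $(v,K)$, where $K$ is a component of $C_v$.
For each edge $e=uv$ of $G$ and each $i\in[q]$, add an edge $e_i$ between $(u,K)$
and $(v,K')$, where $K$ and $K'$ are the components containing $(e,i)$. The classes
are the sets $\{e_1,\ldots,e_q\}$. They are matchings by local consistency. Hence
adjacent edges of $G^*$ come from distinct adjacent edges of $G$, and
$\chi'(G^*)\le\chi'(G)$. Given a full rainbow matching, let $\varphi(e)=i$ if it
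contains $e_i$. For each $v$, the vertices $(e,\varphi(e))$ with $e\in E(v)$ lie in
distinct components of $C_v$, so $\varphi$ is a $C$-coloring.
\end{proof}

In the corollaries below, $\delta$ is the constant of Theorem~\ref{thm-main}.

\begin{corollary}\label{cor-corr}
Let $k$ be sufficiently large and let $q\ge k+k^{1-\delta}$. Every multigraph $G$
with $\chi'(G)\le k$ has a $C$-coloring for every locally consistent edge
$q$-correspondence assignment $C$.
\end{corollary}

For simple graphs, Molloy and Postle~\cite{MP} proved that $(1+o(1))\chi'(G)$
colors suffice with no assumption of consistency. For multigraphs, some assumption
is needed. Join $u$ and $v$ by $k$ parallel edges, and split $2k-2$ colors into
pairs. Let $C_u$ match equal colors, and let $C_v$ match each color with its
partner. No two edges can then use the same pair, so there is no $C$-coloring.
This example uses two different matchings between parallel edges. We do not know
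whether local consistency can be dropped when only one is allowed, that is, for
correspondence coloring of the simple line graph of $G$.

\subsection{Rainbow matchings in multigraphs of bounded degree}

Let $G$ have maximum degree $\Delta$. Aharoni, Berger and Meshulam~\cite{ABM} proved
that a full rainbow matching exists if all classes have size at least $2\Delta$,
and Wdowinski~\cite{Wdo} showed that this is sharp for arbitrary classes. When the
classes are matchings and the edge multiplicities are small, Delcourt and
Postle~\cite{DeP} reduced the bound to $(1+o(1))\Delta$; see also the earlier work
of Gao, Ramadurai, Wanless and Wormald~\cite{GRWW}.

Delcourt and Postle also proposed degree versions of the Aharoni--Berger
conjecture, in which the classes are matchings whose size exceeds $\Delta$ by a
small additive constant. Wdowinski~\cite{Wdo} disproved them. His examples leave
open whether size $(1+o(1))\Delta$ suffices in bipartite multigraphs, and for
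unrestricted multiplicities we know of no earlier improvement of the factor~$2$.
Theorem~\ref{thm-main} and the edge-coloring theorems of K\H{o}nig, Vizing and
Shannon give the answer.

\begin{corollary}\label{cor-degree}
Let $G$ be a multigraph of maximum degree $\Delta$ and maximum multiplicity $\mu$,
with edges partitioned into matchings. Let $k=\Delta$ if $G$ is bipartite, and let
$k=\min\{\Delta+\mu,\lfloor3\Delta/2\rfloor\}$ otherwise. If $\Delta$ is
sufficiently large and all classes have size at least $k+k^{1-\delta}$, then $G$
has a full rainbow matching.
\end{corollary}

The factor $3/2$ is necessary. For even $\Delta$, take $3\Delta/2-1$ disjoint
triangles with all multiplicities $\Delta/2$, and let each of $3\Delta/2$ classes
have one edge in every triangle.

Besides standard probabilistic inequalities, our proof uses only the following
form of the nibble. It is the case of a theorem of Delcourt and Postle in which no
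configurations are forbidden.

\begin{theorem}[Delcourt and Postle~\cite{DeP}]\label{thm-nibble}
For every integer $r\ge2$ and real $\beta>0$, there is $\alpha>0$ such that the
following holds for all sufficiently large $D$. Consider a hypergraph with vertices
partitioned into sets $X$ and $Y$, in which each edge has at most $r$ vertices,
exactly one of them in $X$. Suppose that vertices of $X$ have degree at least
$(1+D^{-\alpha})D$, vertices of $Y$ have degree at most $D$, and any two vertices
lie in at most $D^{1-\beta}$ common edges. Then some matching covers $X$.
\end{theorem}

\subsection{More consequences}

A union of $n$ matchings has chromatic index at most $n$. Thus
Theorem~\ref{thm-main} contains the asymptotic Aharoni--Berger theorems
of~\cite{CPS,Pok}. Corollary~\ref{cor-corr} contains Kahn's theorem on
multigraphs~\cite{KahnMulti}, and our proof does not use hard-core distributions.
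By another result of Kahn~\cite{KahnIndex}, the chromatic index may be replaced by
the fractional chromatic index, with an error term $o(k)$.

We also obtain a version of list edge-coloring in which only the edges that share
a color matter. Wdowinski~\cite{Wdo} showed that the exact statement of this kind
fails even for bipartite graphs.

\begin{corollary}
Let $k$ be sufficiently large, and let $L$ assign lists of size at least
$k+k^{1-\delta}$ to the edges of a multigraph $G$. Suppose that for each color $i$,
the edges whose lists contain $i$ form a multigraph $G_i$ with $\chi'(G_i)\le k$.
Then $G$ has a proper edge-coloring from $L$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm-main} to the disjoint union of the multigraphs $G_i$, where
the copies of each edge of $G$ form one class.
\end{proof}

\section{Merging of matchings}

We will repeatedly replace two matchings by one that behaves like their average.
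Doing so by cutting alternating paths into short pieces is an idea of Arora, Frieze
and Kaplan~\cite{AFK}, developed further by Chekuri, Vondr\'ak and
Zenklusen~\cite{CVZ}. We need a version in which all dependencies are local.
All random variables in this paper take finitely many values.

\begin{lemma}\label{lemma-merge}
Let $P$ and $Q$ be matchings in a simple graph $H$, and let $\ell$ be a positive
integer. There are independent random variables, a matching $N\subseteq P\cup Q$
determined by them, and a fixed set $S(v)$ of these variables for each
$v\in V(H)$, such that
\begin{itemize}
\item[(a)] every edge $b$ satisfies $(1-1/\ell)p(b)\le\Pr[b\in N]\le p(b)$, where
$p(b)=(\mathbf 1_P(b)+\mathbf 1_Q(b))/2$,
\item[(b)] $|S(v)|\le4$, and the variables of $S(v)$ determine which edge at $v$,
if any, belongs to $N$, and
\item[(c)] every variable belongs to $S(v)$ for at most $8\ell$ vertices $v$.
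\end{itemize}
\end{lemma}
\begin{proof}
Put $P\cap Q$ into $N$. The other edges of $P\cup Q$ form vertex-disjoint
alternating paths and cycles that avoid the edges of $P\cap Q$. For such a component
with fewer than $\ell$ edges, one fair coin decides whether its edges in $P$ or its
edges in $Q$ are put into $N$.

For any other component, list the edges cyclically in their natural order; in a
path, the last edge is followed by the first. Divide the list into \emph{blocks} of
consecutive edges, each of size at least $\ell$ and less than $2\ell$. Each block
has one variable. It selects, uniformly and independently, an edge of the block,
called its \emph{cut}, and one of $P$ and $Q$, called its \emph{side}. Cuts are not
put into $N$. For any other edge $b$, find the last cut before $b$ in the cyclic
order, and put $b$ into $N$ if it belongs to the side of the block of that cut.

Two adjacent edges that are not cuts use the same side, and exactly one of them
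belongs to it. Hence $N$ is a matching. An edge of a block is a cut with probability
at most $1/\ell$, and otherwise it is kept with probability $1/2$. This gives (a).

The fate of an edge of a block depends only on the variables of that block and of
the preceding one. Thus we can assign at most two variables to each edge of
$P\cup Q$ that determine its fate, with each variable assigned to at most $4\ell$
edges. Let $S(v)$ consist of the variables assigned to the at most two edges of
$P\cup Q$ at $v$. Then (b) and (c) hold.
\end{proof}

As the size of the multigraph is unbounded, we apply the Local Lemma after every
round of merging, as in the halving argument of Alon~\cite{Alon}. Let $F$ be a
function of a specified set of independent variables. We say that $F$ is
\emph{$\sigma$-stable} if there are numbers $c_\xi\ge0$ such that changing only the
variable $\xi$ changes $F$ by at most $c_\xi$, and
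$(\max_\xi c_\xi)\sum_\xi c_\xi\le\sigma$.

\begin{lemma}\label{lemma-local}
Let $k$ be sufficiently large and let $\gamma=k^{-1/20}$. Consider finitely many
$k^{-1/6}$-stable functions of independent random variables, each sharing a variable
with at most $k^5$ of the others. Then there is an outcome in which
$|F-\E F|\le\gamma/2$ for each of these functions $F$.
\end{lemma}
\begin{proof}
We have $\sum_\xi c_\xi^2\le k^{-1/6}$. By the bounded differences
inequality~\cite{McD},
\[
\Pr\bigl[|F-\E F|>\gamma/2\bigr]\le 2\exp\bigl(-2(\gamma/2)^2k^{1/6}\bigr)
=2\exp\bigl(-k^{1/15}/2\bigr).
\]
This is less than $1/(4k^5)$, so the Lov\'asz Local Lemma~\cite{EL} applies.
\end{proof}

\section{The main result}

We prove a slightly stronger statement, in which the classes need not be matchings.
Theorem~\ref{thm-main} follows from it with $\delta=\eta/2$.

\begin{theorem}\label{thm-general}
There exists $\eta>0$ such that the following holds for all sufficiently large
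integers $k$. Let $G$ be a multigraph with $\chi'(G)\le k$ whose edges are
partitioned into classes $(M_c:c\in X)$. If every class has at least
$k+10k^{1-\eta}$ edges and maximum degree at most $k^{1/100}$, then $G$ has a full
rainbow matching.
\end{theorem}

Let $\alpha$ be given by Theorem~\ref{thm-nibble} for $r=4$ and $\beta=1/8$, and let
$\eta=\min\{\alpha,1/100\}$. For the rest of the paper, fix a large $k$ and a
multigraph $G$ as in Theorem~\ref{thm-general}. Note that $G$ has maximum degree at
most $k$. Let $s$ be the integer with $k^2\le2^s<2k^2$, and put
\[
\eps=k^{-\eta},\qquad \gamma=k^{-1/20},\qquad \ell=\lceil k^{1/10}\rceil,\qquad
m=\lceil(1+10\eps)k\rceil.
\]
Then $m\le2k$ and $s\gamma\le k^{-1/50}\le\eps^2$. By deleting edges, we may assume
that every class has exactly $m$ edges.

For an edge $e$, let $\bar e$ be the pair of its ends. For a pair $b$ of vertices,
let $\mu(b)$ be the number of edges $e$ with $\bar e=b$. An edge $e$ is \emph{heavy}
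if $\mu(\bar e)\ge k^{2/3}$, and \emph{light} otherwise. Let $H$ be the simple graph
on $V(G)$ whose edges are the pairs $\bar e$ with $e$ heavy. For a non-empty sequence
$\cN$ of matchings of $H$, let $y_\cN(b)$ be the fraction of its terms that contain
the edge $b$, and let
\[
f_\cN(v)=1-\sum_{b\ni v}y_\cN(b)
\]
be the fraction of its terms that do not cover the vertex $v$.

We begin with the following sequence $\cN_0$ of length $2^s$. Partition $E(G)$ into
$k$ matchings, possibly empty. The heavy edges of each give a matching of $H$. List
each of these $k$ matchings $\lfloor(1-\eps)2^s/k\rfloor$ times, and fill the
remaining places with empty matchings. Let
$\rho=2^{-s}\lfloor(1-\eps)2^s/k\rfloor$ and $f_0=f_{\cN_0}$. Then
$1-2\eps\le\rho k\le1-\eps$, and $y_{\cN_0}(b)=\rho\mu(b)$ for every $b\in E(H)$. If
$d(v)$ is the number of light edges at $v$, then
\begin{equation}\label{eq-free}
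f_0(v)\ge1-\rho(k-d(v))\ge\eps+\rho d(v).
\end{equation}
For a light edge $e$ with ends $u$ and $v$, let $a(e)=\rho/(f_0(u)f_0(v))$. By
\eqref{eq-free},
\begin{equation}\label{eq-a}
a(e)\le\frac1{k\eps^2}\le k^{-49/50}\qquad\text{and}\qquad
\mu(\bar e)\,a(e)\le k^{-3/10}.
\end{equation}

We keep track of the \emph{supply} $A_c$ of each class and the \emph{load} $B_u$ of
each vertex, defined by
\begin{align*}
A_c(\cN)&=\sum_{\substack{e\in M_c\\ \text{heavy}}}\frac{y_\cN(\bar e)}{\mu(\bar e)}
+\sum_{\substack{e=uv\in M_c\\ \text{light}}}a(e)f_\cN(u)f_\cN(v),\\
B_u(\cN)&=\sum_{\substack{e=uv\in E(u)\\ \text{light}}}a(e)f_\cN(v).
\end{align*}
Merging may correlate the two ends of a light edge and so reduce the supply. This
affects few edges at any one vertex, but it may affect all edges of one class. We
record the loss as a \emph{debt} of the edge, to be repaid at the end. For a function
$\lambda$ on $E(G)$ and a set $Z$ of edges, write $\lambda(Z)=\sum_{e\in Z}\lambda(e)$.

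\begin{definition}
For $0\le j\le s$, a \emph{$j$-state} consists of a sequence $\cN$ of $2^{s-j}$
matchings of $H$ and a function $\lambda:E(G)\to[0,\infty)$, zero on heavy edges,
such that
\begin{itemize}
\item[(S1)] $A_c(\cN)+\lambda(M_c)\ge1+7\eps-j\gamma$ for every $c\in X$,
\item[(S2)] $B_u(\cN)\le1-\eps+j\gamma$ for every vertex $u$, and
\item[(S3)] $\lambda(e)\le j\,a(e)$ for every light edge $e$, and
$\lambda(E(u))\le j\gamma$ for every vertex $u$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lemma-start}
The sequence $\cN_0$ with $\lambda=0$ is a $0$-state.
\end{lemma}
\begin{proof}
Every edge of $M_c$ contributes $\rho$ to the supply. Hence
$A_c(\cN_0)=\rho m\ge(1-2\eps)(1+10\eps)\ge1+7\eps$. By \eqref{eq-free}, we have
$B_u(\cN_0)=\rho d(u)/f_0(u)\le1-\eps/f_0(u)\le1-\eps$. Condition (S3) is trivial.
\end{proof}

The main step halves the number of matchings.

\begin{lemma}\label{lemma-step}
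If $j<s$ and a $j$-state exists, then a $(j+1)$-state exists.
\end{lemma}
\begin{proof}
Let $(\cN,\lambda)$ be a $j$-state. Split $\cN$ into $t=2^{s-j-1}\le k^2$ pairs, and
apply Lemma~\ref{lemma-merge} to each pair, independently. Let
$\cN'=(N_1,\ldots,N_t)$ be the resulting random sequence, and let $S_i(v)$ be the
sets of variables for the $i$th pair. Write $y,f,y',f'$ for
$y_\cN,f_\cN,y_{\cN'},f_{\cN'}$. By Lemma~\ref{lemma-merge}(a),
\begin{equation}\label{eq-means}
(1-1/\ell)y(b)\le\E y'(b)\le y(b),\qquad f(v)\le\E f'(v)\le f(v)+1/\ell.
\end{equation}

We first define the new debts. For distinct vertices $u$ and $v$, let $n(u,v)$ be the
number of indices $i$ with $S_i(u)\cap S_i(v)\ne\emptyset$. For a light edge $e=uv$,
let
\[
\lambda'(e)=\lambda(e)+a(e)\,n(u,v)/t^2,
\]
and let $\lambda'$ be zero on heavy edges. This function is not random. As
$n(u,v)\le t$, the debt of $e$ grows by at most $a(e)$. For fixed $u$ and $i$,
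Lemma~\ref{lemma-merge}(b) and (c) show that $S_i(u)$ meets $S_i(v)$ for at most
$32\ell$ vertices $v$. Thus $\sum_v n(u,v)\le32\ell t$, and \eqref{eq-a} gives
\[
\lambda'(E(u))-\lambda(E(u))\le32\ell k^{-3/10}\le\gamma.
\]
Hence $\lambda'$ satisfies (S3) for $j+1$.

Next we estimate the expectations. We have $f'(v)=\frac1t\sum_iZ_{i,v}$, where
$Z_{i,v}$ indicates that $N_i$ does not cover $v$. The indicators $Z_{i,u}$ and
$Z_{i',v}$ are independent unless $i=i'$ and $S_i(u)$ meets $S_i(v)$, and their
covariance is always at least $-1$. Together with \eqref{eq-means}, this gives
\[
\E[f'(u)f'(v)]\ge f(u)f(v)-n(u,v)/t^2.
\]
So for each light edge, the new debt makes up for the expected loss of supply. Using
\eqref{eq-means} for the heavy edges and then (S1), we obtain
\begin{equation}\label{eq-supply}
\begin{split}
\E A_c(\cN')+\lambda'(M_c)&\ge(1-1/\ell)\bigl(A_c(\cN)+\lambda(M_c)\bigr)\\
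&\ge1+7\eps-j\gamma-2/\ell\ \ge\ 1+7\eps-j\gamma-\gamma/2.
\end{split}
\end{equation}
By \eqref{eq-a}, the sum of $a(e)$ over the light edges at $u$ is at most $k^{1/50}$.
Therefore
\begin{equation}\label{eq-load}
\E B_u(\cN')\le B_u(\cN)+k^{1/50}/\ell\le1-\eps+j\gamma+\gamma/2.
\end{equation}

It remains to check that Lemma~\ref{lemma-local} applies to the functions
$A_c(\cN')$ and $B_u(\cN')$. Say that a variable \emph{touches} $v$ if it belongs to
some $S_i(v)$. Each vertex is touched by at most $4t$ variables, and each variable
touches at most $8\ell$ vertices. Changing one variable changes only one matching
$N_i$, so it changes each value of $y'$ and $f'$ by at most $1/t$.
\begin{itemize}
\item The term of $A_c(\cN')$ for an edge $e$ depends only on the at most $8t$
variables touching an end of $e$. Each of them changes this term by at most
$2k^{-2/3}/t$. A variable affects at most $8\ell k^{1/100}$ terms. Hence we can take
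$\max c_\xi\le16\ell k^{1/100-2/3}$ and $\sum c_\xi\le16mk^{-2/3}\le32k^{1/3}$.
The product is $O(k^{11/100-1/3})$.
\item The function $B_u(\cN')$ is a linear combination of values $f'(v)$. By
\eqref{eq-a}, its coefficients are at most $k^{-3/10}$, and their sum is at most
$k^{1/50}$. Hence we can take $\max c_\xi\le8\ell k^{-3/10}$ and
$\sum c_\xi\le4k^{1/50}$. The product is $O(k^{-9/50})$.
\end{itemize}
Thus all these functions are $k^{-1/6}$-stable. Each depends on at most
$8tm\le16k^3$ variables. A vertex meets at most $k$ classes and has at most $k$
neighbors, so each variable is used by at most $16\ell k$ functions. Each function
therefore shares a variable with at most $256\ell k^4\le k^5$ others.

By Lemma~\ref{lemma-local}, in some outcome all these functions are within $\gamma/2$
of their expectations. By \eqref{eq-supply} and \eqref{eq-load}, the pair
$(\cN',\lambda')$ then satisfies (S1) and (S2) for $j+1$.
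\end{proof}

After $s$ steps, one matching is left. We repay the debts inside a small random set
of vertices; such a reserve is also used in~\cite{CPS}.

\begin{lemma}\label{lemma-weights}
There are a matching $N$ of $H$ and a function $w:E(G)\to[0,k^{-2/3}]$ such that
\begin{itemize}
\item[(a)] $w(M_c)\ge1+2\eps$ for every $c\in X$,
\item[(b)] $w(E(u))\le1$ for every vertex $u$,
\item[(c)] if $e$ is heavy and $w(e)>0$, then $\bar e\in N$, and no light edge of
positive weight shares an end with $e$, and
\item[(d)] the light edges between any two vertices have total weight at most
$k^{-1/4}$.
\end{itemize}
\end{lemma}
\begin{proof}
By Lemmas~\ref{lemma-start} and~\ref{lemma-step}, there is an $s$-state
$(\cN,\lambda)$. Let $N$ be the only term of $\cN$, and let $U$ be the set of vertices
not covered by $N$. Then $y_\cN$ and $f_\cN$ are the indicator functions of $N$ and
$U$. Let $R$ contain each vertex independently with probability $\eps$, and set
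\[
w(e)=\begin{cases}
1/\mu(\bar e)&\text{if $e$ is heavy, $\bar e\in N$ and $\bar e\cap R=\emptyset$},\\
a(e)&\text{if $e$ is light and $\bar e\subseteq U\setminus R$},\\
\lambda(e)/\eps^2&\text{if $e$ is light and $\bar e\subseteq R$},\\
0&\text{otherwise}.
\end{cases}
\]
By (S3) and \eqref{eq-a}, a light edge has weight at most $sk^{-24/25}$. Hence all
weights are at most $k^{-2/3}$, and (d) holds since $sk^{2/3-24/25}\le k^{-1/4}$.
Light edges of positive weight have both ends in $U\cup R$, and heavy edges of
positive weight have no end there. This gives (c).

For (b), consider a vertex $u$. If $u\in R$, then $w(E(u))\le s\gamma/\eps^2\le1$ by
(S3). If $u\in U\setminus R$, then $w(E(u))\le B_u(\cN)\le1$ by (S2). Otherwise $u$
lies in an edge $b\in N$, and only the $\mu(b)$ edges $e$ with $\bar e=b$ can
contribute to $w(E(u))$, each at most $1/\mu(b)$.

It remains to choose $R$ so that (a) holds. By (S1),
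\[
\E w(M_c)=(1-\eps)^2A_c(\cN)+\lambda(M_c)\ge(1-\eps)^2(1+6\eps)\ge1+3\eps.
\]
Changing whether $v\in R$ changes $w(M_c)$ by at most $|M_c\cap E(v)|\,k^{-2/3}$.
These numbers have maximum at most $k^{1/100-2/3}$ and sum at most $4k^{1/3}$, so
$w(M_c)$ is $k^{-1/6}$-stable. A class shares a vertex with at most $2mk\le4k^2$ other
classes. As $\gamma/2\le\eps$, Lemma~\ref{lemma-local} gives an outcome
satisfying (a).
\end{proof}

Large multiplicities no longer matter, because each edge of $N$ can be treated as a
single vertex.

\begin{proof}[Proof of Theorem~\ref{thm-general}]
Take $N$ and $w$ from Lemma~\ref{lemma-weights}, and let $D=k^2$. For an edge
$e\in M_c$ of positive weight with ends $u$ and $v$, define a subset $h(e)$ of the
disjoint union of $X$, $N$ and $V(G)$ by
\[
h(e)=\begin{cases}\{c,\bar e\}&\text{if $e$ is heavy},\\
\{c,u,v\}&\text{if $e$ is light}.\end{cases}
\]
Form a hypergraph by taking $\lfloor Dw(e)\rfloor$ copies of each $h(e)$ and adding a
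new private vertex to each copy. Its edges are distinct and have at most four
vertices, exactly one of them in $X$. Let $Y$ be the set of its vertices outside $X$.

By Lemma~\ref{lemma-weights}(a), each $c\in X$ has degree at least
\[
(1+2\eps)D-m\ge(1+\eps)D\ge(1+D^{-\alpha})D.
\]
By Lemma~\ref{lemma-weights}(b), each vertex of $Y$ has degree at most $D$; for a
vertex $b\in N$, apply (b) to an end of $b$. A pair containing a private vertex lies
in at most one edge. Any other pair containing a vertex of $X$ lies in at most
$Dk^{1/100-2/3}$ edges. The only remaining pairs that lie in an edge are pairs of
vertices of $G$, and by Lemma~\ref{lemma-weights}(d) they lie in at most $Dk^{-1/4}$
edges. Thus any two vertices lie in at most $D^{7/8}$ common edges.

By Theorem~\ref{thm-nibble}, the hypergraph has a matching that covers $X$. It selects
an edge $e_c\in M_c$ of positive weight for each $c\in X$, so that the sets $h(e_c)$
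are pairwise disjoint. The selected light edges therefore have no common ends. The
selected heavy edges correspond to distinct edges of the matching $N$, so they have no
common ends either. By Lemma~\ref{lemma-weights}(c), no selected heavy edge meets a
selected light edge. Hence $\{e_c:c\in X\}$ is a full rainbow matching of $G$.
\end{proof}

\end{document}
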